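\documentclass[reqno,11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}^1}
\newcommand{\mI}{\mathcal{I}}
\newcommand{\mJ}{\mathcal{J}}
\newcommand{\msE}{\mathscr{E}}
\newcommand{\ma}{\mathfrak{a}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Tr}{Tr}
\renewcommand{\pmod}[1]{\ (\mathrm{mod}\ #1)}

\title{Bilinear forms with Kloosterman sums via multiplicative energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

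\begin{abstract}
We give a short proof of the Blomer--Pascadi bound for bilinear forms with Kloosterman sums to an arbitrary modulus $c$. It treats all moduli at once, and rests on Cauchy--Schwarz, the divisor bound, and one application of Weil's bound for a single Kloosterman sum. The resulting estimate is somewhat stronger: for sums of length $\sqrt{c}$, it saves $c^{-1/28}$ in place of $c^{-1/32}$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The main result}
Many problems about automorphic forms lead to sums
\[
    \sum_{m \in \mI} \sum_{n \in \mJ} \alpha_m \beta_n S(am,n;c),
    \qquad
    S(m,n;c) := \sum_{x \in (\Z/c\Z)^\times} e\Big(\frac{m\bar{x} + nx}{c}\Big),
\]
in which $\mI, \mJ$ are intervals of length $N \le c$, and nothing is known about the coefficients beyond their $2$-norms $\|\alpha\|, \|\beta\|$. Under the restriction $(m,n,c) = 1$, Parseval's identity and Weil's bound give the estimate $\|\alpha\|\|\beta\| c^{o(1)}\min(c, N\sqrt{c})$. The difficulty is to do better near the crossover $N = \sqrt{c}$.

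For general moduli, the strongest result known to us is due to Blomer and Pascadi \cite[Theorem 1.1]{BP}. Under the hypotheses of Theorem \ref{thm:main} below, they obtain the bound
\begin{equation}\label{eq:BP}
    \|\alpha\|\|\beta\| c^{1+o(1)}
    \Big(\frac{N^{1/8}}{c^{3/32}} + \frac{N^{5/16}}{c^{3/16}} + \frac{N^{2/3}}{c^{7/18}}\Big).
\end{equation}
The purpose of this paper is to give a simpler proof of their theorem, in a sharper form. Put
\[
    \Delta(N,c) := \min\Big(1,\ \frac{N^2}{c^{3/2}} + \frac{N^5}{c^3}\Big).
\]

\begin{theorem}\label{thm:main}
Suppose that $1 \le N \le c$ are integers, that $a \in (\Z/c\Z)^\times$, and that $\mI, \mJ$ are intervals of at most $N$ integers each. Then all complex sequences $(\alpha_m)_{m \in \mI}$ and $(\beta_n)_{n \in \mJ}$ satisfy
\begin{equation}\label{eq:main}
    \mathop{\sum\sum}_{\substack{m \in \mI,\, n \in \mJ \\ (m,n,c) = 1}} \alpha_m \beta_n S(am,n;c)
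    \ll \|\alpha\|\|\beta\|\, c^{1+o(1)} \Delta(N,c)^{1/14}.
\end{equation}
The condition $(m,n,c) = 1$ may be omitted when $\mI = \mJ = \{1,\ldots,N\}$.
\end{theorem}

This contains \cite[Theorem 1.1]{BP} for every $N$ and $c$, because $\Delta(N,c) \le 1$ implies
\[
    \Delta(N,c)^{1/14} \le \Delta(N,c)^{1/16} \le \frac{N^{1/8}}{c^{3/32}} + \frac{N^{5/16}}{c^{3/16}}.
\]

\begin{remark}
At $N = \sqrt{c}$, the saving in \eqref{eq:main} is $c^{-1/28}$, and that in \eqref{eq:BP} is $c^{-1/32}$. Earlier savings include $c^{-1/64}$ for prime $c$, due to Kowalski--Michel--Sawin \cite{KMS1}, and $c^{-1/700}$ and $c^{-1/100}$ for general $c$, due to Pascadi \cite{P} and Mili\'cevi\'c--Qin--Wu \cite{MQW} respectively. The bound \eqref{eq:main} is non-trivial for
\[
    c^{11/24+\eps} < N < c^{3/5-\eps},
\]
while the corresponding exponents for \eqref{eq:BP} are $13/28$ and $7/12$. For special moduli more is known: \cite{KMS2} reaches $N > c^{3/8+\eps}$ for primes, and \cite{P} saves $c^{-1/12}$ at $N = \sqrt c$ for squares of primes. We do not consider the variants for unequal lengths in \cite[\S 5]{BP}.
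\end{remark}

\subsection{Sketch of the argument for prime moduli}
This subsection is informal, and the proof does not depend on it. Let $c = p$ be prime and $N \approx \sqrt{p}$, and let $p\lambda$ be the norm of the bilinear form. After a Fourier transform, $\alpha$ becomes a function $f$ on the projective line with frequencies in $\mI$, and $\lambda$ measures the size of $Af$, where $A = P_\mJ W P_\mI$. Here $W$ is the inversion $x \mapsto -a/x$, and the frequency cutoffs $P_\mI, P_\mJ$ are averages of translations $T^h$ with $|h| \lesssim \sqrt{p}$. Replacing $A$ by $AA^*A$ gives
\[
    \lambda^6 \lesssim \frac{1}{p} \sum_{|h|,|k| \lesssim \sqrt{p}} \|P_\mJ\, WT^hWT^kW f\|^2.
\]
Up to a translation on the left, which does not affect the norm, $WT^hWT^kW$ is $W$ composed with an affine map of slope $(hk-a)^2/a^2$. The affine map moves the frequencies of $f$ to a dilate of $\mI$, and by the divisor bound each slope occurs $p^{o(1)}$ times with $hk \neq 0$.

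We thus have about $p$ unit vectors which are nearly orthogonal: the mean square of their inner products is $\lesssim \msE/p$, where $\msE$ is the multiplicative energy of $|\alpha|$. So many nearly orthogonal vectors cannot concentrate on the range of $P_\mJ$, whose dimension is essentially $N$. Quantitatively, this gives $\lambda^{12} \lesssim N\msE/p$. For an extremal $\alpha$ we show that $\msE \lesssim \lambda^{-2}$, and hence $\lambda^{14} \lesssim p^{-1/2}$.

\subsection{General moduli and earlier approaches}
For composite $c$, the residue $hk-a$ need not be invertible. We then sort the pairs $(h,k)$ by the $T$-orbit of the point $WT^hWT^kW\infty$, and run the same argument on each orbit. This costs only a factor $c^{o(1)}$.

Shkredov \cite{S} studied these bilinear forms through M\"obius transformations for prime moduli, and the formulation on $\PP(\Z/c\Z)$ that we use is due to Pascadi \cite[\S 2.2]{P}. The threefold product also has precedents. In \cite[\S 5]{S}, its lower-left entry is used to reduce a count of matrices to a count of products, and \cite{P} combines a similar count with a sixth moment of singular values. What we add is to apply this product to one fixed vector, and to use the near orthogonality of the resulting dilates.

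The proof in \cite{BP} instead expands a fourth moment as a trace. It uses representations of $\SL_2(\Z/c\Z)$ and amplification to reach a sum of Jacobi symbols, which is estimated by H\"older's inequality, three counting arguments and Weil's bound for character sums. Moduli with a large square-full part require in addition the main technical theorem of \cite{P}. None of these ingredients is needed here, and we quote no result from \cite{BP}, \cite{P} or \cite{S}.

\section{Notation and preliminaries}

\subsection{General notation}
We put $e(t) := e^{2\pi i t}$, and $\bar{x}$ denotes the inverse of a residue $x$. A bound containing $c^{o(1)}$ holds with $c^\eps$ in its place for each $\eps > 0$, with a constant depending only on $\eps$. Weil's bound \cite[Corollary 11.12]{IK} states that
\begin{equation}\label{eq:weil}
    |S(m,n;c)| \le \tau(c)\, (m,n,c)^{1/2} c^{1/2}.
\end{equation}
For $1 \le X \le c^2$, $d \ge 1$ and any integer $y$, the divisor bound $\tau(n) \ll n^{o(1)}$ gives
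\begin{equation}\label{eq:divisor}
    \#\{(x_1,x_2) \in \Z^2 : 0 < |x_1x_2| \le X,\ x_1x_2 \equiv y \pmod{d}\}
    \ll c^{o(1)}\Big(1 + \frac{X}{d}\Big).
\end{equation}
We also recall that a unit modulo $c$ has at most $2\tau(c)$ square roots.

Inner products are linear in the first variable. If $F$ is a self-adjoint matrix and $(v_i)$ is a finite family of vectors, then
\begin{equation}\label{eq:bessel}
    \sum_i \langle Fv_i, v_i\rangle \le (\Tr F^2)^{1/2} \Big(\sum_{i,j} |\langle v_i,v_j\rangle|^2\Big)^{1/2}.
\end{equation}
This standard relative of Bessel's inequality is the Cauchy--Schwarz inequality $|\Tr(FM)|^2 \le \Tr(F^2)\Tr(M^2)$ for $M = \sum_i v_iv_i^*$.

\subsection{The projective line}
Let $\PP = \PP(\Z/c\Z)$ be the set of column vectors $(x,y)$ modulo $c$ with $\gcd(x,y,c) = 1$, taken up to multiplication by units. We write its points as $[x:y]$, put $\infty := [1:0]$, and call the points $[x:1]$ \emph{affine}. The group $\GL_2(\Z/c\Z)$ acts on $\PP$, and hence acts unitarily on $\ell^2(\PP)$ by $(gf)(z) := f(g^{-1}z)$. Let
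\[
    T := \begin{pmatrix} 1 & 1 \\ 0 & 1 \end{pmatrix},
    \qquad
    W := \begin{pmatrix} 0 & -a \\ 1 & 0 \end{pmatrix}.
\]
Since $W^2$ is scalar, $W$ acts on $\ell^2(\PP)$ as a self-adjoint involution. A \emph{cusp} is an orbit of $T$ on $\PP$. The \emph{denominator} of $[x:y]$ is $\gcd(y,c)$; it is constant on each cusp.

\begin{lemma}\label{lem:cusps}
For $d \mid c$, there are at most $c/d$ points and at most $\min(d,c/d)$ cusps with denominator $d$. In particular, $\PP$ has at most $\tau(c)c$ points and at most $\tau(c)\sqrt{c}$ cusps.
\end{lemma}

\begin{proof}
After scaling by a unit, a point with denominator $d$ has the form $[x:d]$. As $T[x:d] = [x+d:d]$, its cusp is determined by $x \pmod{d}$. Next, two points $[x:y]$, $[x':y']$ with $xy' = x'y$ coincide: choosing $r,s$ with $rx+sy = 1$, we have $(x',y') = (rx'+sy')\cdot(x,y)$. Hence the point $[x:d]$ itself is determined by $x \pmod{c/d}$.
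\end{proof}

For $m \in \Z/c\Z$, define $\psi_m \in \ell^2(\PP)$ to be $c^{-1/2}e(-mx/c)$ at $[x:1]$, and zero at the non-affine points. These $c$ vectors are orthonormal. The point $W[x:1] = [-a:x]$ is affine precisely when $x$ is a unit, so
\begin{equation}\label{eq:TW}
    T\psi_m = e\Big(\frac{m}{c}\Big)\psi_m,
    \qquad
    \langle W\psi_m,\psi_n\rangle = \frac{S(am,n;c)}{c}.
\end{equation}
In particular,
\begin{equation}\label{eq:trivial}
    \text{every submatrix of } \big(S(am,n;c)\big)_{m,n \in \Z/c\Z} \text{ has operator norm at most } c.
\end{equation}
A matrix $b = \left(\begin{smallmatrix} u & s \\ 0 & \bar{u}\end{smallmatrix}\right)$ permutes the affine points by $x \mapsto u^2x + us$, whence
\begin{equation}\label{eq:dilation}
    b\,\psi_m = e\Big(\frac{m\bar{u}s}{c}\Big)\psi_{\bar{u}^2 m}.
\end{equation}

\subsection{Frequency cutoffs}
From now on $N \le c$, the intervals $\mI,\mJ$ are non-empty with at most $N$ elements, and
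\[
    H := \Big\lceil \frac{c}{6N} \Big\rceil \asymp \frac{c}{N}.
\]
Note that an integer $h$ with $|h| < H$ satisfies $|h| < c/(6N)$. Fix $m_0 \in \mI$, and define an operator on $\ell^2(\PP)$ and its multiplier by
\[
    P_\mI := \frac{1}{H}\sum_{0 \le h < H} e\Big(-\frac{hm_0}{c}\Big) T^h,
    \qquad
    \kappa_\mI(m) := \frac{1}{H}\sum_{0 \le h < H} e\Big(\frac{h(m-m_0)}{c}\Big).
\]
Then $\|P_\mI\| \le 1$ and $P_\mI\psi_m = \kappa_\mI(m)\psi_m$. Taking real parts, we see that
\begin{equation}\label{eq:lower}
    |\kappa_\mI(m)| \ge \tfrac12 \qquad (m \in \mI).
\end{equation}
Multiplying out gives a Fej\'er kernel: for certain weights with $|w_\mI(h)| \le 1/H$,
\begin{equation}\label{eq:fejer}
    F_\mI := P_\mI^*P_\mI = P_\mI P_\mI^* = \sum_{|h|<H} w_\mI(h)T^h,
    \qquad
    |\kappa_\mI(m)|^2 = \sum_{|h|<H} w_\mI(h)\, e\Big(\frac{hm}{c}\Big).
\end{equation}
We use the same notation for $\mJ$. A cusp with $L$ points contributes $L$ to the trace of $T^h$ on $\ell^2(\PP)$ if $L \mid h$, and nothing otherwise. Since the eigenvalues of $F_\mJ$ lie in $[0,1]$, Lemma \ref{lem:cusps} gives
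\begin{equation}\label{eq:trace}
    \Tr F_\mJ^2 \le \Tr F_\mJ \le \sum_{\text{cusps } \ma} \frac{|\ma|}{H}\Big(1 + \frac{2H}{|\ma|}\Big)
    \ll c^{o(1)}(N + \sqrt{c}).
\end{equation}

\section{From Kloosterman sums to multiplicative energy}

We regard $(\alpha_m)_{m \in \mI}$ as a function on $\Z/c\Z$ that vanishes outside $\mI$, and set
\[
    \nu(r) := \sum_{m \in \Z/c\Z} |\alpha_m\alpha_{rm}|,
    \qquad
    \msE(\alpha) := \sum_{r \in (\Z/c\Z)^\times} \nu(r)^2.
\]

\begin{proposition}\label{prop:to-energy}
Suppose that $N \le c^{3/4}$ and $\|\alpha\| = \|\beta\| = 1$. Then
\[
    \lambda := \frac{1}{c}\Big|\sum_{m \in \mI}\sum_{n \in \mJ} \alpha_m\beta_n S(am,n;c)\Big|
    \qquad\text{satisfies}\qquad
    \lambda^{12} \ll c^{o(1)}\, \frac{(N+\sqrt{c})^3}{c^2}\, \msE(\alpha).
\]
\end{proposition}

\begin{proof}
\emph{Step 1: Cubing the operator.}
Consider the unit vectors $f := \sum_{m \in \mI} \alpha_m\psi_m$ and $f' := \sum_{n \in \mJ} \overline{\beta_n}\psi_n$. By \eqref{eq:lower}, we can write $f = P_\mI v$ and $f' = P_\mJ^* v'$ with $\|v\|,\|v'\| \le 2$. With $A := P_\mJ WP_\mI$, it follows from \eqref{eq:TW} that
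\[
    \lambda = |\langle Wf,f'\rangle| = |\langle Av,v'\rangle| \le 2\|Av\|.
\]
H\"older's inequality in an orthonormal eigenbasis of $A^*A$ gives
\[
    \|Av\|^6 = \langle A^*Av,v\rangle^3 \le \|v\|^4\langle (A^*A)^3v,v\rangle = \|v\|^4\|AA^*Av\|^2.
\]
By \eqref{eq:fejer}, we have
\[
    AA^*Av = P_\mJ WF_\mI WF_\mJ Wf = \sum_{|h|,|k|<H} w_\mI(h)w_\mJ(k)\, P_\mJ\, g_{h,k}f,
\]
where
\begin{equation}\label{eq:word}
    g_{h,k} := WT^hWT^kW = \begin{pmatrix} -ak & a^2 \\ hk-a & -ah \end{pmatrix},
    \qquad \det g_{h,k} = a^3.
\end{equation}
We apply Cauchy--Schwarz, and use $\|P_\mJ\, g_{h,k}f\| \le 1$ for the $O(H)$ pairs with $hk = 0$. This yields
\begin{equation}\label{eq:cubed}
    \lambda^6 \ll \frac{1}{H} + \frac{1}{H^2}\sum_{\omega \in \Omega}\|P_\mJ\, g_\omega f\|^2,
    \qquad
    \Omega := \{(h,k) \in \Z^2 : 0 < |h|,|k| < H\}.
\end{equation}

\emph{Step 2: Near orthogonality at one cusp.}
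Fix a cusp $\ma$, and let $\Omega_\ma := \{\omega \in \Omega : g_\omega\infty \in \ma\}$. For $\omega \in \Omega_\ma$, choose integers $t_\omega$ so that all the matrices $\gamma_\omega := T^{t_\omega}g_\omega$ send $\infty$ to the same point. The matrix $\gamma_\omega$ has the same bottom row and determinant as $g_\omega$. As $T$ is unitary and commutes with $P_\mJ$, we also have
\begin{equation}\label{eq:invariance}
    \|P_\mJ\, g_\omega f\|^2 = \|P_\mJ\, \gamma_\omega f\|^2 = \langle F_\mJ\gamma_\omega f,\gamma_\omega f\rangle.
\end{equation}

Let $\omega = (h,k)$ and $\omega' = (h',k')$ lie in $\Omega_\ma$. Then $b := \gamma_\omega^{-1}\gamma_{\omega'}$ fixes $\infty$ and has determinant $1$, so $b = \left(\begin{smallmatrix} u & s \\ 0 & \bar{u}\end{smallmatrix}\right)$ for some unit $u$ and some $s$. By \eqref{eq:dilation},
\[
    |\langle \gamma_{\omega'}f,\gamma_\omega f\rangle| = |\langle bf,f\rangle| \le \nu(u^2).
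\]
Comparing lower-left entries in $\gamma_{\omega'} = \gamma_\omega b$, we find from \eqref{eq:word} that
\[
    h'k' - a \equiv u(hk-a) \pmod{c}.
\]
So once $\omega$ and $u$ are given, \eqref{eq:divisor} leaves $\ll c^{o(1)}(1+H^2/c)$ choices for $\omega'$. Each unit $r$ equals $u^2$ for at most $2\tau(c)$ units $u$, and therefore
\[
    \sum_{\omega,\omega' \in \Omega_\ma} |\langle \gamma_{\omega'}f,\gamma_\omega f\rangle|^2
    \ll c^{o(1)}\, |\Omega_\ma| \Big(1+\frac{H^2}{c}\Big)\msE(\alpha).
\]
Together with \eqref{eq:bessel}, \eqref{eq:trace} and \eqref{eq:invariance}, this shows that
\begin{equation}\label{eq:one-cusp}
    \sum_{\omega \in \Omega_\ma}\|P_\mJ\, g_\omega f\|^2 \ll c^{o(1)}\, |\Omega_\ma|^{1/2} Q^{1/2},
    \qquad
    Q := (N+\sqrt{c})\Big(1+\frac{H^2}{c}\Big)\msE(\alpha).
\end{equation}

\emph{Step 3: Summing over cusps.}
If $g_{h,k}\infty$ has denominator $d$, then $hk \equiv a \pmod{d}$. By \eqref{eq:divisor}, this holds for $\ll c^{o(1)}(1+H^2/d)$ pairs in $\Omega$. Cauchy--Schwarz and Lemma \ref{lem:cusps} now give
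\[
    \sum_\ma |\Omega_\ma|^{1/2}
    \ll c^{o(1)}\sum_{d \mid c} \min\Big(d,\frac{c}{d}\Big)^{1/2}\Big(1+\frac{H^2}{d}\Big)^{1/2}
    \ll c^{o(1)}(\sqrt{c}+H^2)^{1/2}
    \ll c^{o(1)}H,
\]
where the last step uses $N \le c^{3/4}$. Since $Q \ge \msE(\alpha) \ge \nu(1)^2 = 1$, we conclude from \eqref{eq:cubed} and \eqref{eq:one-cusp} that $\lambda^6 \ll c^{o(1)}Q^{1/2}/H$. The proposition follows on squaring, because $H^{-2} + c^{-1} \asymp (N+\sqrt{c})^2/c^2$.
\end{proof}

\section{Bounding the energy}

For constant coefficients, the multiplicative energy of an arbitrary interval has been studied in \cite{ACZ,GG,CS}. The following weighted estimate is of the same kind, and its proof is a completion followed by a divisor count.

\begin{proposition}\label{prop:energy}
Suppose that $\|\alpha\| = 1$, and that $\alpha$ is supported on those $m \in \mI$ with $(m,c) = 1$. Then
\[
    \msE(\alpha) \ll \frac{N^2}{c} + c^{o(1)}N\max_m|\alpha_m|^2.
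\]
\end{proposition}

\begin{proof}
Let $r$ be a unit. By \eqref{eq:lower}, \eqref{eq:fejer} and orthogonality, the number of non-zero terms in the sum $\nu(r)$ is at most
\[
    16\sum_{m \in \Z/c\Z}|\kappa_\mI(m)|^2|\kappa_\mI(rm)|^2
    \le \frac{16c}{H^2}\,\#\{|h|,|k|<H : h+kr \equiv 0 \pmod{c}\}.
\]
We apply Cauchy--Schwarz to $\nu(r)$, sum over $r$, and write $m' \equiv rm \pmod{c}$. This gives
\begin{equation}\label{eq:energy-dual}
    \msE(\alpha) \le \frac{16c}{H^2}\sum_{m,m' \in \mI}|\alpha_m|^2|\alpha_{m'}|^2\,
    \#\{|h|,|k|<H : hm+km' \equiv 0 \pmod{c}\}.
\end{equation}
Only units $m$ contribute, so $k = 0$ forces $h = 0$. These terms give $16c/H^2 \ll N^2/c$.

We claim that for each $m \in \mI$, there are $\ll c^{o(1)}H$ solutions $(h,k,m')$ with $k \neq 0$. To see this, write the congruence as
\[
    k(m-m') \equiv (h+k)m \pmod{c},
\]
and note that $|k(m-m')| < c$ and $|h+k| < c$. If $m' = m$, then $h = -k$ because $m$ is a unit, which leaves $O(H)$ solutions. If $m' \neq m$, then for each of the $O(H)$ values of $h+k$, the bound \eqref{eq:divisor} with $X = d = c$ leaves $\ll c^{o(1)}$ pairs $(k,m-m')$. This proves the claim.

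The terms with $k \ne 0$ therefore contribute $\ll c^{1+o(1)}H^{-1}\max_{m'}|\alpha_{m'}|^2$ to \eqref{eq:energy-dual}, and $c/H \ll N$.
\end{proof}

\section{Bounds for bilinear forms with Kloosterman sums}

We first combine the two propositions in the case where $m$ is coprime to the modulus. The theorem then follows by extracting common factors.

\begin{proposition}\label{prop:coprime}
The bound \eqref{eq:main} holds if the condition $(m,n,c) = 1$ is replaced by $(m,c) = 1$.
\end{proposition}

\begin{proof}
Let $K$ be the matrix with entries $S(am,n;c)/c$, indexed by $m \in \mI$ with $(m,c) = 1$ and by $n \in \mJ$. We must show that $\lambda := \|K\|$ satisfies $\lambda^{14} \ll c^{o(1)}\Delta(N,c)$. By \eqref{eq:trivial} we have $\lambda \le 1$, so we may assume that $\Delta(N,c) < 1$, and in particular that $N \le c^{3/5}$. We may also assume that $\lambda > 0$.

Choose a unit vector $\beta$ with $\|K\beta\| = \lambda$, and let $\alpha$ be the complex conjugate of $K\beta/\lambda$. Then $\|\alpha\| = 1$ and $\sum_{m,n} \alpha_m K_{m,n}\beta_n = \lambda$. By Cauchy--Schwarz and \eqref{eq:weil},
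\[
    |\alpha_m|^2 \le \frac{1}{\lambda^2}\sum_{n \in \mJ}|K_{m,n}|^2 \le \frac{\tau(c)^2N}{\lambda^2c}.
\]
As $\lambda \le 1$, Proposition \ref{prop:energy} gives $\msE(\alpha) \ll c^{o(1)}N^2/(\lambda^2c)$. Inserting this into Proposition \ref{prop:to-energy}, we obtain
\[
    \lambda^{14} \ll c^{o(1)}\,\frac{N^2(N+\sqrt{c})^3}{c^3} \ll c^{o(1)}\Big(\frac{N^2}{c^{3/2}} + \frac{N^5}{c^3}\Big). \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By the divisor bound, it suffices to treat the terms of \eqref{eq:main} with a fixed value of $d = (m,c)$. For these, the condition $(m,n,c) = 1$ reads $(n,d) = 1$.

Suppose that some prime $p \mid d$ satisfies $p^2 \mid c$. The substitution $x \mapsto x + c/p$ permutes the units modulo $c$ and preserves $am\bar{x} \pmod{c}$. It shows that $S(am,n;c) = e(n/p)S(am,n;c)$, so all the terms vanish.

Otherwise $d$ is square-free and coprime to $q := c/d$, and $(m,q) = 1$. The Chinese remainder theorem gives
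\[
    S(am,n;c) = S(0,\bar{q}n;d)\, S(a\bar{d}m,\bar{d}n;q) = \mu(d)\, S(a\bar{d}^{\,2}m,n;q).
\]
We absorb the conditions $d \mid m$ and $(n,d) = 1$ into $\alpha$ and $\beta$. If $N \le q$, we apply Proposition \ref{prop:coprime} with modulus $q$. This suffices, since $\Delta(N,q) \le d^3\Delta(N,c)$ implies $q\Delta(N,q)^{1/14} \le c\Delta(N,c)^{1/14}$. If $N > q$, we cut each of $\mI,\mJ$ into at most $\lceil N/q\rceil$ intervals of length at most $q$. By \eqref{eq:trivial} and Cauchy--Schwarz, the sum is then at most $q\lceil N/q\rceil\|\alpha\|\|\beta\| \le 2N\|\alpha\|\|\beta\|$ in absolute value. This also suffices, since $\Delta(N,c) \ge (N/c)^2 \ge (N/c)^{14}$. We have proved \eqref{eq:main}.

Finally, let $\mI = \mJ = \{1,\ldots,N\}$, and split the unrestricted sum according to $d = (m,n,c)$, so that $d \le N$. We have
\[
    S(am,n;c) = \frac{\phi(c)}{\phi(c/d)}\, S\Big(a\frac{m}{d},\frac{n}{d};\frac{c}{d}\Big),
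    \qquad
    \frac{\phi(c)}{\phi(c/d)} \le d,
    \qquad
    \Delta\Big(\Big\lfloor\frac{N}{d}\Big\rfloor,\frac{c}{d}\Big) \le \Delta(N,c).
\]
Hence \eqref{eq:main}, with modulus $c/d$ and length $\lfloor N/d\rfloor$, bounds each of the at most $\tau(c)$ pieces by the required quantity.
\end{proof}

\begin{remark}
If $\mI = \{1,\ldots,N\}$, the energy is easier to estimate. For a unit vector $\alpha$ supported on units, Cauchy--Schwarz and \eqref{eq:divisor} give
\[
    \msE(\alpha) = \sum_{y \in \Z/c\Z}\Big(\sum_{mm' \equiv y \pmod{c}}|\alpha_m\alpha_{m'}|\Big)^2 \ll c^{o(1)}\Big(1+\frac{N^2}{c}\Big).
\]
In this case, Proposition \ref{prop:to-energy} alone bounds the sum in Proposition \ref{prop:coprime} by $\|\alpha\|\|\beta\|c^{1-1/24+o(1)}$ for $N \le \sqrt{c}$, and not even Weil's bound is needed.
\end{remark}

\end{document}
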